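\documentclass[oneside,letterpaper]{amsart}

\usepackage{hyperref}
\usepackage{enumerate}
\usepackage{amssymb}

\providecommand{\Z}{\mathbb{Z}}
\providecommand{\N}{\mathbb{N}}
\providecommand{\R}{\mathbb{R}}
\providecommand{\T}{\mathbb{T}}
\providecommand{\F}{\mathbb{F}}
\providecommand{\E}{\mathbb{E}}
\providecommand{\HH}{\mathbf{H}}
\providecommand{\II}{\mathbf{I}}
\providecommand{\spn}[1]{\langle#1\rangle}
\DeclareMathOperator{\dor}{dor}
\DeclareMathOperator{\Bohr}{Bohr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\In}{In}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title{The Number of Colors in Rado's Theorem}
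\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many colors can be needed to show that a linear system is not partition regular. For $d\ge56$ variables and coefficients of size at most $H$, the answer is $(\log\log H)^{1-\Theta(1/d)}$ as $H\to\infty$. The proofs use entropy, Bohr sets and Brouwer's fixed point theorem.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{$k$-coloring} of a set assigns one of $k$ colors to each of its elements. A vector with entries in a colored set is \emph{monochromatic} if all its entries have one color, and \emph{rainbow} if no color is repeated. An integer matrix $A$ is \emph{$k$-regular} if $\ker(A)$ contains a monochromatic vector under every $k$-coloring of $\N$, and \emph{regular} if this holds for every $k$.

Rado's Theorem \cite{rado} says that $A$ is regular exactly when its columns can be split into an ordered list of blocks, so that the sum of each block lies in the span of the columns of the earlier blocks. For one equation with nonzero coefficients, this means that some nonempty subset of the coefficients has sum zero. De Loera, La Haye, Montejano, Oliveros and Rold\'an-Pensado \cite{rainbowrado} found the rainbow counterpart of this theorem. They characterized the \emph{rainbow regular} matrices: those for which, when $k$ is large, every $k$-coloring of $\{1,\dots,kn\}$ with classes of size $n$ gives a rainbow vector in the kernel.

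Neither theorem says how many colors are needed before a matrix shows its true behavior. On the rainbow side this question is studied in \cite{rainbowrado} for Fibonacci sequences, and Geneson \cite{geneson} recently settled it for arithmetic progressions. This paper treats the monochromatic side, where the question goes back to Rado.

\begin{definition}
The \emph{degree of regularity} $\dor(A)$ of a non-regular matrix $A$ is the largest $k$ for which $A$ is $k$-regular (or $0$ if there is none). The \emph{height} of $A$ is the largest absolute value of an entry. We write $f(d,H)$ for the maximum of $\dor(A)$ over all non-regular integer matrices with $d$ columns and height at most $H$.
\end{definition}

\begin{conjecture}[Rado's Boundedness Conjecture \cite{rado}]\label{conj}
For each $d$, the function $f(d,H)$ is bounded independently of $H$.
\end{conjecture}

Fox and Kleitman \cite{foxkleitman} proved this for $d=3$, by showing that a $24$-regular equation in three variables is regular. Chang, De Loera and Wesley \cite{cdw} computed many degrees of regularity in that case; see also \cite[Section 11]{probl}. For general $d$, the equations of Alexeev and Tsimerman \cite{at} and of Golowich \cite{golowich} give $f(d,H)\ge d-1$ for large $H$. Rado's own coloring, by the last nonzero digit in a suitable prime base, gives $f(d,H)=O_d(\log H)$.

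Our main theorem shows that, for large $d$, the truth is a power of $\log\log H$, and it determines the distance from the exponent to $1$ up to a constant factor.

\begin{theorem}\label{thm:main}
Fix $d$, and let $H$ be sufficiently large.
\begin{enumerate}[(i)]
\item We have $f(d,H)\le(\log\log H)^{1-\frac1{d+2}}$.
\item If $d\ge56$, then $f(d,H)\ge(\log\log H)^{1-\frac{55}{d}}$. This is attained by an explicit single equation with nonzero coefficients.
\end{enumerate}
\end{theorem}

In particular Conjecture \ref{conj} fails, and part (i) is the statement that replaces it. We have not optimized the constants $55$ and $56$, and we do not determine the exact exponent for a given $d$. The theorem can also be read as an estimate for the smallest matrix that passes the test with $k$ colors without being regular.

\begin{corollary}\label{cor}
Let $d\ge56$, and let $H_d(k)$ be the least height of an integer matrix with $d$ columns that is $k$-regular but not regular. For large $k$,
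$$\exp\exp\big(k^{1+\frac1{d+1}}\big)\le H_d(k)\le\Big\lceil\exp\exp\big(k^{1+\frac{55}{d-55}}\big)\Big\rceil .$$
\end{corollary}

Both exponents have the same origin: in a free abelian group of rank $r$, a set of size $v$ has boundary of order at least $v^{1-1/r}$, and this order is attained. For (i) we filter the characters of $\F_p$ by layers of about this size. For (ii) we use the fact that, inside a Bohr set, the sumset of some color class is governed by a few additional characters. A fixed point argument then finds two Bohr sets with the same color whose additional characters do not obstruct a solution. An isoperimetric inequality keeps the rank of these Bohr sets small.

Bohr sets have been used for regular equations by Cwalina and Schoen \cite{cwalina} and by Sanders \cite{sandersrado}. The one deep result we quote is an almost-periodicity theorem of Schoen and Sisask \cite{ss}, which builds on \cite{crootsisask,sandersbog}. Our isoperimetric inequality adapts the extremal subset argument of Petridis \cite{petridis} to entropy, with conditioning in place of passing to a subset, as in \cite{ggmt}.

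Section \ref{sec:proof} contains the proofs. In Section \ref{sec:ex} we give examples that compare Theorem \ref{thm:main} with the rainbow setting and show the role of its hypotheses.

\section{Proof of Theorem \ref{thm:main} and its corollary}\label{sec:proof}

Let $\T=\R/\Z$, let $\|\chi\|$ be the distance from $\chi\in\T$ to $0$, and put $e(\chi)=e^{2\pi i\chi}$. For a subset $X$ of an abelian group, $nX$ is the $n$-fold sumset and $n\cdot X=\{nx:x\in X\}$. We write $\spn{X}_n$ for the set of integer combinations of elements of $X$ with coefficients in $[-n,n]$, and $\spn X=\spn X_1$.

Let $\Omega$ be a symmetric set containing $0$. A finite set $\Gamma$ is \emph{dissociated modulo $\Omega$} if no nontrivial combination of its elements with coefficients in $\{0,\pm1\}$ lies in $\Omega$. If $\Gamma$ is a maximal such subset of $X$, then
\begin{equation}\label{eq:span}
X\subseteq\spn\Gamma+\Omega.
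\end{equation}
For $\Omega=\{0\}$ we just say \emph{dissociated}, and $\dim X$ denotes the largest size of a dissociated subset of $X$.

Entropy $\HH$ and mutual information $\II$ are taken with natural logarithms. For independent $X,Y,Z$ we have the inequality of Kaimanovich and Vershik \cite{kv}:
\begin{equation}\label{eq:kv}
\HH(X+Y+Z)-\HH(Y+Z)\le\HH(X+Y)-\HH(Y).
\end{equation}

We begin with the coloring behind part (i).

\begin{lemma}\label{lem:modp}
Let $p$ be an odd prime and $m=\lceil\log_2p\rceil$. Suppose that no nonempty subfamily of $a_1,\dots,a_n\in\F_p$ has sum zero. Then $\F_p\setminus\{0\}$ can be colored with $O_n(m^{1-1/(n+1)}\log^3m)$ colors so that, for each nonempty $I_0\subseteq\{1,\dots,n\}$, the equation $\sum_{i\in I_0}a_ix_i=0$ has no monochromatic solution.
\end{lemma}

\begin{proof}
Assume that $a_n=1$. For nonempty $I$ let $s_I=\sum_{i\in I}a_i$, and let $s$ be the product of all the $s_I$. Put $r=n+1$. Let $\mathcal M_t$ be the set of formal monomials of degree at most $t$ in the $r$ generators
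$$2,\ a_1,\ \dots,\ a_{n-1},\ s^{-1},$$
with $\mathcal M_t=\emptyset$ for $t<0$. Each monomial has a nonzero value in $\F_p$, and each $a_i/s_I$ is a sum of $O_n(1)$ monomials of degree $O_n(1)$. For $y\in\F_p$ write $\|y\|$ for $\|y/p\|$.

Take independent fair bits $\xi_w$, one for each monomial, and order the monomials by degree and then lexicographically. Let
$$h_w=\HH\Big(\sum_{w'\le w}\xi_{w'}w'\Big)-\HH\Big(\sum_{w'<w}\xi_{w'}w'\Big).$$
Then $0\le h_w\le1$ and $\sum_wh_w\le m$. Multiplication by a generator $g$ preserves the order and is a bijection of $\F_p$, so \eqref{eq:kv} gives $h_{gw}\le h_w$. A monomial of degree $t\ge1$ has some exponent at least $t/r$. Fixing the generator with this exponent and dividing by its powers, we see that the corresponding monomials of degree $t$ contribute at most $rm/t$. Hence
\begin{equation}\label{eq:layer}
\sum_{\deg w=t}h_w\le\min\{(t+1)^{r-1},\,r^2m/t\}=O_n(m^{1-1/r}).
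\end{equation}

Let $b$ be the least integer with $2^b\ge8(m+1)^r$. Choose a maximal $\Gamma_t\subseteq\mathcal M_t$ that is dissociated modulo $\spn{\mathcal M_{t-b}}$. The sum of the $\xi_ww$ over $w\in\mathcal M_{t-b}\cup\Gamma_t$ determines the bits indexed by $\Gamma_t$. So $|\Gamma_t|\log2$ is at most the sum of the $h_w$ over $\mathcal M_t\setminus\mathcal M_{t-b}$, and \eqref{eq:layer} gives $|\Gamma_t|=O_n(bm^{1-1/r})$. Also $|\Gamma_t|\le m$.

The \emph{level} of $x\ne0$ is the least $t$ such that $\|wx\|>1/4$ for some $w\in\mathcal M_t$. Repeated doubling shows that $t\le m$, and that
\begin{equation}\label{eq:decay}
\|wx\|\le2^{-i-1}\qquad\text{for all }i\ge1\text{ and }w\in\mathcal M_{t-i}.
\end{equation}
Thus $\|yx\|\le1/16$ for all $y\in\spn{\mathcal M_{t-b}}$. By \eqref{eq:span}, some $w\in\Gamma_t$ has $\|wx\|\ge1/(8m)$. So the list $(2^iw:w\in\Gamma_t,\ 0\le i\le b)$ contains a monomial $\gamma$ with $\|\gamma x\|>1/4$.

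Let $b'=b+C$, with $C$ large in terms of $n$. We color $x$ by its level modulo $b'$, by the position of $\gamma$ in the list, and by the location of each $\gamma a_is_I^{-1}x$, viewed in $\T$, among $100n$ equal arcs. This uses $O_n(b^3m^{1-1/r})$ colors.

Suppose that $(x_i)_{i\in I_0}$ is a monochromatic solution. Let $I$ index the entries of smallest level $t$, and fix $i_0\in I$. These entries share the same $\gamma\in\mathcal M_{t+b}$. Multiply the equation by $\gamma/s_I$. The terms indexed by $I$ add up to within $1/100$ of $\gamma x_{i_0}$. The other entries have level at least $t+b'$, so by \eqref{eq:decay} their terms add up to within $1/100$ of $0$. This contradicts $\|\gamma x_{i_0}\|>1/4$.
\end{proof}

We now define the equation for part (ii). Fix $r\ge5$, and then a constant $\eta>0$ that is small in terms of $r$. Until the end of Lemma \ref{lem:fixed}, implied constants depend only on $r$, and $k$ is large in terms of $r$. Put
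$$j=\lceil k^{1/(r-4)}\rceil,\qquad u_0=1,\qquad u_i=(10r)^{(j+1)^{i-1}}\quad(1\le i\le r),$$
$$q_0=(10r)^{(j+1)^r},\qquad q=q_0!,\qquad L=\lceil j\log^2k\rceil,\qquad\sigma=q^{3L+1}.$$
With $\mathcal A=\{1,\sigma u_1,\dots,\sigma u_r,\sigma^3\}$, our equation is
\begin{equation}\label{eq:main}
\sum_{a\in\mathcal A}a\,(x_{a,1}+\dots+x_{a,4})=\sum_{a\in\mathcal A}(a+\sigma)(y_{a,1}+\dots+y_{a,4}).
\end{equation}
It has $8(r+2)$ variables. There are $M=\binom{j+r}r\ge kj^4/r!$ monomials of degree at most $j$ in $u_1,\dots,u_r$, and they are distinct powers of $10r$. So every nontrivial $\{0,\pm1\}$-combination of them is a nonzero integer of size at most $q_0$, and therefore divides $q$.

Let $N$ be an odd integer that is large in terms of $k$. Write $\T_n=\frac1n\Z/\Z$ and
$$G=\T_N,\qquad J=[-1/N,1/N]\subseteq\T,\qquad X_*=\{0,\pm1/N\},\qquad O_n=\T_{q^n}+q^nJ.$$
The next lemma is our isoperimetric inequality. It says that a set which hardly grows under the dilations $u_i$ must be large, once we disregard the sets $O_n$.

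\begin{lemma}\label{lem:iso}
Let $S\subseteq\T$ be finite, with $h=\log|S|\ge9$, and suppose that no two distinct elements of $S$ differ by an element of $O_{n+2}$. If $u_0\cdot S+\dots+u_r\cdot S$ is covered by $e^{(1+2/j)h}$ translates of $O_n$, then
$$h\ge\frac{M}{400\log(4M+2)}.$$
\end{lemma}

\begin{proof}
Put $\lambda=1+3/j$ and $\delta=q_0/q$, and let $X$ be uniform on $S$. For each tuple in $S^{r+1}$, fix the center $\pi(x_0,\dots,x_r)$ of a covering translate that contains $\sum u_ix_i$. Given a random variable $Z$ jointly distributed with $X$, take independent copies $(X_i,Z_i)_{i=0}^r$ of $(X,Z)$, write $\pi=\pi(X_0,\dots,X_r)$, and set
$$\Phi(Z)=\lambda\HH(X\mid Z)-\HH(\pi\mid Z_0,\dots,Z_r).$$
A constant $Z$ has $\Phi(Z)\ge h/j$. Fix $Z$ with $\Phi(Z)\ge\max\{h/j,\ \sup\Phi-\delta\}$.

The variables $\pi,X_1,\dots,X_r$ determine $X_0$, so $\HH(\pi\mid Z_0,\dots,Z_r)\ge\HH(X\mid Z)$. It follows that $\HH(X\mid Z)\ge h/3$. If $X',X''$ are conditionally independent copies of $X$ given $Z$, then Fano's inequality gives $h/3\le\log2+h\Pr[X'\ne X'']$. Hence
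\begin{equation}\label{eq:fano}
\Pr[X'\ne X'']\ge1/4.
\end{equation}
For any further variable $W$, comparing $\Phi(Z,W)$ with $\Phi(Z)$ gives
\begin{equation}\label{eq:petridis}
\II(\pi;W_0,\dots,W_r\mid Z_0,\dots,Z_r)\le\lambda\,\II(X;W\mid Z)+\delta.
\end{equation}

Call a random element $\nu$ of $\T$ a \emph{noise} if it is the sum of a uniform point of $O_{n+1}$ and an independent variable. For a list $\mathbf w=(w_1,\dots,w_c)$ of integers, define
$$F(\mathbf w,\nu)=\II\Big(X^1,\dots,X^c;\ \nu+\sum_{l}w_lX^l\ \Big|\ Z^1,\dots,Z^c\Big),$$
where the $(X^l,Z^l)$ are independent copies of $(X,Z)$, independent of $\nu$.

\begin{claim}\label{cl:growth}
Let $1\le w_l\le q_0$ for all $l$, and let $\nu$ be a noise. Let $\mathbf w'$ be the list of all $(r+1)c$ products $u_iw_l$, and let $\nu'=\sum_{i=0}^ru_i\nu_i$ for independent copies $\nu_i$ of $\nu$. Then $\nu'$ is a noise, and
$F(\mathbf w',\nu')\le\lambda F(\mathbf w,\nu)+2\delta c$.
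\end{claim}

\begin{proof}
Since $u_0=1$, the variable $\nu'$ is a noise. Let $T^l=\nu+\sum_{l'\le l}w_{l'}X^{l'}$ and $W^l=(T^l,Z^1,\dots,Z^{l-1})$. The chain rule, starting from the last index, gives
$$F(\mathbf w,\nu)=\sum_l\II(X^l;W^l\mid Z^l).$$
Take $r+1$ independent copies of this whole system, marked by a subscript $i$. Put $U^l=\sum_iu_iT_i^l$ and $\pi^l=\pi(X_0^l,\dots,X_r^l)$, and let $\mathcal Z^l$ consist of all $Z_i^{l'}$ with $l'\le l$. In the same way,
\begin{align*}
F(\mathbf w',\nu')&=\sum_l\II(X_0^l,\dots,X_r^l;U^l\mid\mathcal Z^l)\\
&=\sum_l\Big(\II(\pi^l;U^l\mid\mathcal Z^l)+\II(X_0^l,\dots,X_r^l;U^l\mid\pi^l,\mathcal Z^l)\Big).
\end{align*}
As $U^l$ is a function of $W_0^l,\dots,W_r^l$, the first term is at most $\lambda\II(X^l;W^l\mid Z^l)+\delta$ by \eqref{eq:petridis}.

For the second term, condition on $\pi^l$ and $\mathcal Z^l$. Then $U^l$ is the sum of three independent variables: $w_l(\sum_iu_iX_i^l-\pi^l)\in w_l\cdot O_n$, a uniform point of $O_{n+1}$, and a remainder. The last two are independent of the $X_i^l$. So the second term is at most the logarithm of the ratio between the measures of $O_{n+1}+w_l\cdot O_n$ and $O_{n+1}$. This is at most $\log(1+q_0/q)\le\delta$.
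\end{proof}

Apply the claim $j$ times, starting with the list $(1)$ and a uniform point of $O_{n+1}$. We obtain a list $\mathbf w$ that contains all $M$ monomials, and a noise $\nu$, with
$$F(\mathbf w,\nu)\le\lambda^j\big(h+2\delta(r+1)^j\big)\le23h.$$
This noise takes values in $O'=\T_{q^{n+1}}+(r+1)^jq_0q^{n+1}J$.

Keep one entry of the list for each monomial $w$, and condition on the variables $X^l$ of the other entries. Generate the copy of $X$ attached to $w$ by choosing, with a fair bit $\xi_w$, one of two conditionally independent samples $X'_w,X''_w$. Put $z_w=X'_w-X''_w$. Conditioning on all these samples, we get
\begin{equation}\label{eq:bits}
\II\Big((\xi_w);\ \nu+\sum_w\xi_wwz_w\ \Big|\ (z_w)\Big)\le23h.
\end{equation}

Go through the monomials in increasing order, and put $w$ in a set $\mathcal D$ if $wz_w$ lies outside
$$\Omega_w=\spn{\{w'z_{w'}:w'\in\mathcal D,\ w'<w\}}+2O'.$$
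Given the other bits, the sum in \eqref{eq:bits} determines the bits indexed by $\mathcal D$. Hence $\E|\mathcal D|\le23h/\log2\le34h$.

Let $\Omega=\spn{\{wz_w:w\in\mathcal D\}}+2O'$, let $z$ be a new independent copy of $X'-X''$, and let $\mathcal D'=\{w:wz\notin\Omega\}$. Since $z_w$ is independent of $\Omega_w\subseteq\Omega$, we have $\E|\mathcal D'|\le\E|\mathcal D|$. By \eqref{eq:fano} there is an outcome with $z\ne0$ and $|\mathcal D|+|\mathcal D'|\le\mu$, where $\mu=272h$.

In this outcome, the subset sums of $(wz)_{w\notin\mathcal D'}$ lie in at most $(2M+1)^\mu$ translates of $2MO'$. If $2^{M-\mu}>(2M+1)^\mu$, then two of them lie in the same translate. So $cz\in4MO'$ for some nonzero integer $c$ dividing $q$. Since $4M(r+1)^jq_0\le q$, this forces $z\in O_{n+2}$, against the hypothesis. Therefore $M\log2\le\mu\log(4M+2)$.
\end{proof}

The following definition records the frequencies that can obstruct a solution of \eqref{eq:main}. For $E\subseteq G$, say that $\chi\in\T$ is a \emph{witness of type $\varepsilon\in\{0,1\}$ for $E$} if
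$$(a+\varepsilon\sigma)\chi\in E+J\qquad\text{for all }a\in\mathcal A.$$
Let $\In(E)$ consist of $X_*$ together with all $\psi\in G$ such that $\psi\in\sigma\chi+J$ for some witness $\chi$. This set increases with $E$, and it is symmetric if $E$ is. Put
$$V=\lceil kj^{5/2}\rceil,$$
and call $X\subseteq G$ \emph{admissible} if it is symmetric, contains $X_*$, and has $\dim X\le V$.

\begin{lemma}\label{lem:closure}
Let $Y$ be admissible, let $\Gamma\subseteq G$ have size $g\le k\log^{13}k$, and let $t\le k^{\log k}$ be a positive integer. Put $E=\spn\Gamma_2+2tY$. If $Y\subseteq\In(E)$, then $\In(E)$ is admissible.
\end{lemma}

\begin{proof}
The hypothesis gives $u_i\cdot Y\subseteq E+Y+3u_rJ$ for $1\le i\le r$. Let $s_a=2t(V+1)(4rt)^a$ for $0\le a\le L$. Then $\log s_L=O(j\log^4k)$, and for $a<L$,
\begin{equation}\label{eq:step}
\sum_{i=0}^ru_i\cdot(s_aY)\subseteq\spn\Gamma_{s_L}+s_{a+1}Y+s_Lu_rJ.
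\end{equation}
Let $S_a$ be a largest subset of $s_aY$ in which no two distinct elements differ by an element of $O_{3(L-a)}$, and let $h_a=\log|S_a|$. Then $s_aY\subseteq S_a+O_{3(L-a)}$. Since $\dim Y\le V$,
\begin{equation}\label{eq:apriori}
h_a\le V\log(2s_L+1)=O(kj^{7/2}\log^4k).
\end{equation}

We first show that $h_0\le V_1$, where $V_1=kj^2\log^{18}k$. Suppose not. Since $(1+1/j)^L$ exceeds the bound \eqref{eq:apriori}, there is a first $a<L$ with $h_{a+1}\le(1+1/j)h_a$. For this $a$ we have $h_a>V_1\ge jg\log(2s_L+1)$. By \eqref{eq:step}, the set $\sum_iu_i\cdot S_a$ is covered by $e^{(1+2/j)h_a}$ translates of $O_{3(L-a)-2}$. Lemma \ref{lem:iso} now gives $h_a\gg kj^4/\log k$, contradicting \eqref{eq:apriori}.

It follows that $(V+1)(E+J)$ is covered by $e^{2V_1}$ translates of $O_{3L+1}=\T_\sigma+\sigma J$.

Suppose that $\In(E)$ has a dissociated subset of size $V+1$. At least $V/2$ of its elements come from witnesses of a single type $\varepsilon$. Fix a witness for each of these. If $\chi$ is a subset sum of the fixed witnesses, then $(1+\varepsilon\sigma)\chi$ and $(\sigma^3+\varepsilon\sigma)\chi$ both lie in $(V+1)(E+J)$. Sort the subsets into at most $e^{4V_1}$ classes, according to covering translates that contain these two points.

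Let $\chi,\chi'$ come from the same class, and put $\psi=\sigma(\chi-\chi')$. Then
$$(1+\varepsilon\sigma)(\chi-\chi')\in\T_\sigma+2\sigma J,\qquad(\sigma^2+\varepsilon)\psi\in\T_\sigma+2\sigma J.$$
Multiplying by $\sigma$, we see that $(1+\varepsilon\sigma)\psi$ and $\sigma(\sigma^2+\varepsilon)\psi$ lie in $2\sigma^2J$. These two multipliers are coprime because $\sigma$ is even. Hence $\|\psi\|\le C_\sigma/N$, where $C_\sigma$ does not depend on $N$. As $N$ is large, the second inclusion above must hold with the zero element of $\T_\sigma$, and then $\|\psi\|\le2/(\sigma N)\le1/N$.

So the subsets in one class give only $O(V)$ different subset sums of our dissociated set. This yields $2^{V/2}=O(Ve^{4V_1})$, which is false for large $k$.
\end{proof}

For $\Theta\subseteq G$, let $\Bohr(\Theta,\rho)$ be the set of integers $x$ with $|x|<N/2$ and $|e(\chi x)-1|\le\rho$ for all $\chi\in\Theta$. We also view it as a subset of $\Z/N\Z$. If $1/N\in\Theta$, then its elements satisfy $|x|\le\rho N/4$. With $n=|\Theta|$, this Bohr set is \emph{regular} if replacing $\rho$ by $(1+\delta)\rho$ changes its size by a proportion at most $12n|\delta|$ whenever $|\delta|\le1/(12n)$. There is always a regular Bohr set with the same frequencies and radius in $[\rho/2,\rho]$; see \cite{ss}. We write $\mu_S$ for the uniform probability measure on $S$.

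\begin{theorem}[Schoen and Sisask {\cite[Theorem 5.4]{ss}}]\label{thm:ss}
Let $\Bohr(\Theta,\rho)$ be regular, with $|\Theta|=n$, and let $0<\eta<1$. Let $S_1,S_2,S_3\subseteq\Z/N\Z$ be nonempty, with $|S_1+\Bohr(\Theta,\rho)|\le\kappa|S_1|$ and $\beta=|S_2|/|S_3|\le1$. Then there are $P\subseteq G$, a number $m\ge\max\{1,|P|\}$ and $\rho'\le\rho$ with
$$m\ll\eta^{-2}\log^2(2/\eta\beta)\log(2/\beta)\log(2\kappa),\qquad\rho'\gg\frac{\rho\eta\beta^{1/2}}{n^2m},$$
such that translation by any element of $\Bohr(\Theta\cup P,\rho')$ changes $\mu_{S_1}*\mu_{S_2}*1_{S_3}$ by at most $\eta$ at every point.
\end{theorem}

From now on we fix a $k$-coloring of $\Z\setminus\{0\}$. For a random integer $K$, let $\spec K=\{\chi\in\T:\E\,e(\chi K)\ne0\}$.

\begin{lemma}\label{lem:local}
There are integers $R,\ell\ge2$ of size $k^{O(1)}$ with the following property. To each admissible $X$ one can assign a color, an integer $z\in\Bohr(X,2\eta)$, a set $P\subseteq G$ of size $O(\log^4k)$, and a random integer $K$, such that:
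\begin{enumerate}[(a)]
\item $K\in\Bohr(X,\eta)$ with probability at least $1-\eta$;
\item $\spec K\subseteq\spn P_R+\ell X+J$;
\item if $\widetilde K$ is an independent copy of $K$, then with probability at least $1-3\eta$ the number $z+K+\widetilde K$ is a sum of two integers of the assigned color.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta$ consist of $1/N$ and a maximal dissociated subset of $X$, so that $n=|\Theta|\le V+1$. Choose regular Bohr sets $B_i=\Bohr(\Theta,\rho_i)$, $i=0,1,2$, with
$$\frac{\eta}{2n}\le\rho_0\le\frac\eta n,\qquad\frac{\rho_i}{24n}\le\rho_{i+1}\le\frac{\rho_i}{12n}.$$
Then $B_0\subseteq\Bohr(X,\eta)$ and $|B_i+B_{i+1}|\le2|B_i|$. Since $N$ is large we have $|B_0|\ge2$, so some color class meets $B_0$ in a set $C$ with $|C|\ge|B_0|/2k$. We assign this color to $X$.

Averaging over $x\in B_0+B_1$ gives a set $C'=C\cap(x+B_1)$ of size at least $|B_1|/4k$. Thus $|C'+B_2|\le8k|C'|$ and $|C+C'|\le4k|C|$. Apply Theorem \ref{thm:ss} to $B_2$ and the sets $-C'$, $-C$, $C+C'$. We get $B=\Bohr(\Theta\cup P,\rho')\subseteq B_0$, with $|P|=O(\log^4k)$ and $\rho'\ge k^{-O(1)}$, such that
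\begin{equation}\label{eq:ap}
\Pr_{c\in C,\,c'\in C'}[c+c'+y\in C+C']\ge1-\eta\qquad\text{for all }y\in B.
\end{equation}
The numbers involved have size at most $\eta N$, so this holds in $\Z$ and not only modulo $N$.

Let $K$ take the value $x\in\Z$ with probability proportional to
$$\Big(\frac{\sin(\pi x/N)}{\pi x/N}\Big)^{2R}\prod_{\chi\in\Theta\cup P}\cos^{2R}(\pi\chi x).$$
The first factor has a nonnegative Fourier transform supported in $RJ$. The factor indexed by $\chi$ has nonnegative Fourier coefficients, supported in $\spn{\{\chi\}}_R$, and constant term at least $1/(2R+1)$. This gives (b) with $\ell=R(V+2)$. It also shows that the total weight is $\gg NR^{-1}(2R+1)^{-|\Theta\cup P|}$.

The weight outside $\Bohr(\Theta\cup P,\rho'/2)$ is $O(N(2/\pi)^{2R}+Ne^{-R\rho'^2/16})$. If $R$ is a large enough fixed power of $k$, this is at most $\eta$ times the total weight. This proves (a), and shows that $K+\widetilde K\in B$ with probability at least $1-2\eta$. By \eqref{eq:ap} and averaging, some $z=c+c'$ satisfies (c).
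\end{proof}

Fix these data for every admissible $X$, and denote them by $z_X$, $P_X$ and $K_X$. We have no control over the way $P_X$ depends on $X$. This is why the next lemma needs a fixed point.

\begin{lemma}\label{lem:fixed}
There are admissible sets $X,X'$ with the same assigned color, and a set $E\subseteq G$, such that
$$\spec K_X\cap\spec K_{X'}\subseteq E+J\qquad\text{and}\qquad\In(E)\subseteq X\cap X'.$$
\end{lemma}

\begin{proof}
Let $s=\lceil k\log^6k\rceil$. Given an even function $b:G\to[0,1]$ and $\theta\in[\frac14,\frac12]$, let $B_\theta=\{\chi:b(\chi)>\theta\}$. Put $X_\theta=\In(B_\theta+B_\theta)$ if this set is admissible, and $X_\theta=X_*$ otherwise. Define
$$Q_\theta=\spn{P_{X_\theta}}_R,\qquad\Sigma_\theta=Q_\theta+3\ell X_\theta.$$
These sets are symmetric and contain $0$. For independent uniform $\theta_1,\theta_2,\ldots\in[\frac14,\frac12]$, let $S_i=\Sigma_{\theta_1}+\dots+\Sigma_{\theta_i}$, with $S_0=\{0\}$.

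The distribution of the random set $B_\theta$ depends continuously on $b$. So the map that sends $b$ to the even function $\chi\mapsto\Pr[\chi\in S_s]$ is continuous. By Brouwer's theorem we may choose $b$ with
\begin{equation}\label{eq:fixed}
b(\chi)=\Pr[\chi\in S_s]\qquad\text{for all }\chi\in G.
\end{equation}

\begin{claim}\label{cl:adm}
We have $X_\theta=\In(B_\theta+B_\theta)$ for every $\theta$.
\end{claim}

\begin{proof}
The sets $X_\theta$ form a chain; let $Y$ be the largest. Put $g=4\lceil k\log^{12}k\rceil$ and $t=2gs\ell$. Suppose that $B_{1/4}$ has a subset of size $g$ that is dissociated modulo $tY$. By \eqref{eq:fixed}, some outcome of $S_s$ contains $g/4$ of its elements. Their subset sums lie in at most $(2gR+1)^{O(s\log^4k)}<2^{g/4}$ translates of $gs\ell Y$. Two of them then differ by an element of $tY$, a contradiction.

By \eqref{eq:span}, $B_{1/4}\subseteq\spn\Gamma+tY$ for some $\Gamma$ with $|\Gamma|<g$. Hence
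$$Y\subseteq\In(B_{1/4}+B_{1/4})\subseteq\In(\spn\Gamma_2+2tY).$$
The last set is admissible by Lemma \ref{lem:closure}, and it contains every $\In(B_\theta+B_\theta)$.
\end{proof}

\begin{claim}\label{cl:popular}
For fixed $\theta$ and uniform $\theta'$, we have $Q_\theta\cap\Sigma_{\theta'}\subseteq B_{1/2}$ with probability $1-O(s^{-1}\log^5k)$.
\end{claim}

\begin{proof}
Call $i$ \emph{new} if $Q_\theta\cap\Sigma_{\theta_i}\not\subseteq S_{i-1}$. For each new $i$, choose an element of this intersection outside $S_{i-1}$. The chosen elements are dissociated, since a relation would put the last element involved into the corresponding $S_{i-1}$. A dissociated subset of $Q_\theta$ of size $n$ satisfies $2^n\le(2nR+1)^{O(\log^4k)}$. So there are $O(\log^5k)$ new indices.

The probability that $i$ is new does not increase with $i$. Therefore $s+1$ is new with probability $O(s^{-1}\log^5k)$. On the other hand, if $Q_\theta\cap\Sigma_{\theta_{s+1}}$ contains some $\chi$ with $b(\chi)\le1/2$, then by \eqref{eq:fixed} the index $s+1$ is new with conditional probability at least $1/2$.
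\end{proof}

Take two independent uniform parameters. Their sets have the same assigned color with probability at least $1/k$. With probability $1-o(1/k)$, both parameters are at least $\frac14+\frac1{4s}$ and the inclusion of Claim \ref{cl:popular} holds in both orders. Fix an outcome where all this happens, and name the parameters so that $\theta'\le\theta$.

Put $X=X_\theta$, $X'=X_{\theta'}$ and $E=B_{1/2}+B_{1/2}$. By Claim \ref{cl:adm}, $\In(E)\subseteq X\subseteq X'$. An element of $\ell X$ lies in $S_s$ as soon as $\theta_i\le\theta$ for some $i\le s$. This has probability at least $1-(1-1/s)^s>1/2$, so $\ell X\subseteq B_{1/2}$.

Now let $\psi\in\spec K_X\cap\spec K_{X'}$. Then $\psi\in\chi+\ell X+J$ for some $\chi\in Q_\theta$, and also $\psi\in Q_{\theta'}+\ell X'+J$. Since $G\cap2J=2X_*$, we get
$$\chi\in Q_{\theta'}+(2\ell+2)X'\subseteq\Sigma_{\theta'}.$$
Thus $\chi\in B_{1/2}$, and $\psi\in E+J$.
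\end{proof}

The last ingredient is a standard form of Bernstein's inequality.

\begin{lemma}\label{lem:bern}
Let $\Lambda$ be a random integer, $y\in\Z$ and $0<\rho\le1/3$. If $\|\chi y\|\le\rho$ for all $\chi\in\spec\Lambda$, then the total variation distance between $\Lambda$ and $\Lambda+y$ is $O(\rho)$, with an absolute constant.
\end{lemma}

\begin{proof}
Fix a Schwartz function $\omega$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. Put $W(n)=\rho\omega(\rho n)$. By Poisson summation, $\sum_nW(n)e(n\alpha)=1$ whenever $\|\alpha\|\le\rho$. Comparing Fourier transforms, the law $\mu$ of $\Lambda$ satisfies $\mu(x)=\sum_nW(n)\mu(x-ny)$. Hence
$$\sum_x|\mu(x-y)-\mu(x)|\le\sum_n|W(n-1)-W(n)|\le\rho\int_\R|\omega'|.$$
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]\mbox{}

\noindent\emph{(i):}
Let $A$ be non-regular, with $d$ columns and height at most $H$. After deleting dependent rows, it has at most $d$ rows. Following Rado, we pass to one equation. Take a maximal sequence of disjoint nonempty blocks of columns in which the sum of each block lies in the span of the earlier blocks. Let $U$ be the span of the columns used. By Rado's Theorem some columns remain, and by maximality no nonempty sum of the remaining columns lies in $U$.

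The space $U^\perp$ has a basis of integer vectors with entries $O_d(H^d)$. Fewer than $2^d$ hyperplanes cannot cover a grid of side $2^d$. So some combination $y$ of this basis, with coefficients in $\{1,\dots,2^d\}$, is orthogonal to none of the above sums. Let $a_1,\dots,a_n$ be the nonzero entries of $y^{\mathsf T}A$. They have size $O_d(H^{d+1})$, and none of their nonempty subset sums vanishes.

The product of these subset sums has size $H^{O_d(1)}$. By Chebyshev's estimate, some odd prime $p=O_d(\log H)$ does not divide it. Color $\F_p\setminus\{0\}$ by Lemma \ref{lem:modp}, and give each positive integer the color of its last nonzero digit in base $p$. A monochromatic vector in $\ker(A)$ would give a monochromatic solution of $\sum a_ix_i=0$. Its entries of least $p$-adic valuation would then contradict Lemma \ref{lem:modp}. Therefore
$$\dor(A)=O_d\big((\log\log H)^{1-\frac1{d+1}}(\log\log\log H)^3\big),$$
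which implies (i).\\

\noindent\emph{(ii):}
We first check that \eqref{eq:main} is not regular. Suppose that $n_a$ copies of each $a\in\mathcal A$ have the same total as $n'_a$ copies of each $a+\sigma$, where $0\le n_a,n'_a\le4$. Then
$$\sum_a(n_a-n'_a)a=\sigma\sum_an'_a.$$
Reducing modulo $\sigma$ gives $n_1=n'_1$. After division by $\sigma$, the right side is at most $4(r+2)$. Each term of the sequence $u_1,\dots,u_r,\sigma^2$ is larger than $4(r+2)$ plus four times the sum of the earlier terms. So $n_a=n'_a$ for all $a$, and then all these numbers are zero.

Next we find a monochromatic solution of \eqref{eq:main} in our $k$-coloring of $\Z\setminus\{0\}$. Take $X,X',E$ from Lemma \ref{lem:fixed}, and let $C$ be the class of their common color. Let $i$ range over $2(r+2)$ indices: for each $a\in\mathcal A$, one attached to $X$ and one attached to $X'$. Write $a_i$ for the coefficient. Let $z_i$, $K_i$, $\widetilde K_i$ be as in Lemma \ref{lem:local} for the attached set, with all random variables independent. Put
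$$\Lambda_0=\sum_ia_iK_i,\qquad\Lambda_1=\sum_i(a_i+\sigma)\widetilde K_i,\qquad T=\sum_ia_iz_i+\Lambda_0+\Lambda_1.$$

If $\chi\in\spec\Lambda_\varepsilon$, then $(a+\varepsilon\sigma)\chi\in\spec K_X\cap\spec K_{X'}$ for every $a\in\mathcal A$. So $\chi$ is a witness for $E$, and $\sigma\chi\in(X\cap X')+J$. Consequently $\|\sigma\chi y\|\le\eta$ for every $y$ in $\Bohr(X,2\eta)\cup\Bohr(X',2\eta)$. By Lemma \ref{lem:bern}, adding $\sigma$ times a sum of $O_r(1)$ such integers changes the law of $\Lambda_\varepsilon$ by $O_r(\eta)$ in total variation. Here and below the constants do not depend on $\eta$.

With $Z_i=z_i+K_i+\widetilde K_i$, we have
$$\sum_ia_iZ_i=T-\sigma\sum_i\widetilde K_i,\qquad\sum_i(a_i+\sigma)Z_i=T+\sigma\sum_i(z_i+K_i).$$
In the first identity, condition on the $\widetilde K_i$ and absorb the shift into $\Lambda_0$. In the second, condition on the $K_i$ and absorb the shift into $\Lambda_1$. By Lemma \ref{lem:local}(a), both left sides are within $O_r(\eta)$ of $T$ in total variation.

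By Lemma \ref{lem:local}(c), all the $Z_i$ lie in $C+C$ with probability $1-O_r(\eta)$. Hence, with probability $1-O_r(\eta)$, the integer $T$ lies in both of the sets
$$\sum_ia_i\cdot(C+C)\qquad\text{and}\qquad\sum_i(a_i+\sigma)\cdot(C+C).$$
Since $\eta$ is small, these sets meet. This is a solution of \eqref{eq:main} in $C$.

Given a $\lfloor k/2\rfloor$-coloring of $\N$, color the negative integers by its reflection, using new colors. A monochromatic solution then has entries of one sign, and we may negate it if necessary. So \eqref{eq:main} is $\lfloor k/2\rfloor$-regular. Its height $H_k=\sigma^3+\sigma$ satisfies
$$\log\log H_k=O_r(j^r)=O_r\big(k^{r/(r-4)}\big).$$

Finally let $d\ge56$ and $r=\lfloor d/8\rfloor-2$. To reach exactly $d$ variables, repeat the following step at most seven times: replace a term $ax$ by $(a+c)x-cx'$, where $c$ is $d+1$ times the current height. This creates no zero subset sum, and it keeps all monochromatic solutions, as we may take $x'=x$. The final height is $O_d(H_k)$. Choosing $k$ as large as the bound $H$ allows, we obtain
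$$f(d,H)\gg_d(\log\log H)^{1-4/r}.$$
Since $4/r\le32/(d-23)<55/d$, this proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Each value $f(d,H)$ is finite, so $H_d(k)\to\infty$ with $k$. Part (i) of Theorem \ref{thm:main} then gives $k\le(\log\log H_d(k))^{(d+1)/(d+2)}$, which is the lower bound. For the upper bound, apply part (ii) with $H=\lceil\exp\exp(k^{d/(d-55)})\rceil$.
\end{proof}

\section{Examples}\label{sec:ex}

We first compare the two kinds of regularity. For $n\ge2$ consider
$$A_n=\begin{pmatrix}1&n&-(n+1)\end{pmatrix}.$$
Its kernel contains $(1,1,1)$, and deleting two columns does not lower its rank. So $A_n$ is rainbow regular by the criterion of \cite{rainbowrado}. But every integer vector in $\ker(A_n)$ has $x_1\equiv x_3\pmod n$. Coloring by residues modulo $n$ thus gives classes of equal size and no rainbow solution. In the rainbow setting, then, a matrix with three columns can hide its behavior up to a number of colors that is linear in its height. By Theorem \ref{thm:main}, in the monochromatic setting this number is $o(\log\log H)$ for any fixed number of columns.

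The same criterion shows that \eqref{eq:main} is rainbow regular, since it has at least three nonzero coefficients, of both signs. So part (ii) of Theorem \ref{thm:main} remains true if we only allow rainbow regular matrices.

It matters that $d$ is fixed in part (i). Golowich \cite{golowich} proved that
$$x_1+2x_2+\dots+2^{d-2}x_{d-1}=2^{d-1}x_d$$
has degree of regularity $d-1$, which is the binary logarithm of its height.

Finally, the power saving in Lemma \ref{lem:modp} really uses the absence of zero subset sums. By Schur's Theorem, every $k$-coloring of $\F_p\setminus\{0\}$ has a monochromatic solution of $x+y=z$ once $p>e\,k!+1$. Avoiding this equation therefore takes $\gg\log p/\log\log p$ colors. In contrast, an equation in $n$ variables with no zero subset sum modulo $p$ can be avoided with $(\log p)^{1-1/(n+1)+o(1)}$ colors, uniformly in its coefficients.

\end{document}
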